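\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Ht}{\mathbb H^3}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PSL}{\mathrm{PSL}(2,\mathbb C)}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\hull}{\operatorname{Hull}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}
\title[Surface groups and the simple loop problem]{Convergence of surface group representations and the simple loop problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a map of a closed orientable surface into an orientable 3-manifold either is injective on fundamental groups or kills a loop with boundedly many self-intersections. The bound depends only on the genus. Hence there is one finite cover of the surface on which every non-injective map kills a simple loop. The main step is a convergence theorem: a sequence of representations into torsion-free Kleinian lattices which is asymptotically faithful in every marking is eventually faithful.
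\end{abstract}

\maketitle

\section{Introduction}

Thurston's hyperbolization of fibered 3-manifolds rests on a convergence theorem for Kleinian surface groups. The theory that grew from it now describes sequences of such groups in detail. Brock, Bromberg, Canary and Lecuire \cite{BBCL} read off from the end invariants whether a sequence has a limit, on which side of the limit each parabolic appears, and how the limit wraps around the cusps of a geometric limit.

That theory begins with representations which are known to be faithful. The surfaces met in 3-manifold topology carry no such guarantee, and a basic problem is to recognize the injective ones. By the Loop Theorem, a two-sided embedded surface which is not $\pi_1$-injective kills an essential simple loop. The Simple Loop Conjecture \cite[Problem 3.96]{kirby} asserts the same for every two-sided map of a closed surface.

Here we use the sides of parabolics, and wrapping, to prove the conjecture up to a bounded number of self-intersections, for all orientable targets.

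\begin{theorem}\label{main}
For each $g\ge2$ there is an integer $n(g)$ with the following property. Let $S$ be a closed orientable surface of genus $g$, let $M$ be an orientable 3-manifold, and let $f:S\to M$ be continuous. If $f_*:\pi_1(S)\to\pi_1(M)$ is not injective, then its kernel contains an essential loop with at most $n(g)$ self-intersections.
\end{theorem}

The constant does not depend on $M$ or $f$. It comes from a compactness argument and is not explicit. The conjecture itself is the assertion that $n(g)=0$, which we do not prove.

\begin{corollary}\label{virtual}
For each $S$ as above there are a finite cover $p:\tilde S\to S$ and an element $w\in\pi_1(S)$ such that, for every map $f$ of $S$ to an orientable 3-manifold, the following are equivalent:
\begin{enumerate}
\item $f_*$ is not injective;
\item $f\circ p$ kills an essential simple loop;
\item $f$ kills the image of $w$ under some homeomorphism of $S$.
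\end{enumerate}
\end{corollary}

The substance of Theorem \ref{main} is the hyperbolic case, which we prove for punctured surfaces as well. Let $Y$ be a compact, connected, oriented surface with $\chi(Y)<0$. Following Calegari \cite{calegari}, call a homomorphism of $\pi_1(Y)$ \emph{$n$-incompressible} if it kills no essential loop with at most $n$ self-intersections. Call a representation into $\PSL$ \emph{relative} if it takes the components of $\partial Y$ to parabolic elements. All lattices in this paper are torsion-free.

\begin{theorem}\label{hyperbolic}
There is $n=n(Y)$ such that every relative, $n$-incompressible representation of $\pi_1(Y)$ into a lattice in $\PSL$ is faithful.
\end{theorem}

This is a statement about sequences. Suppose that $\rho_k$ are relative representations into lattices, and that for any homeomorphisms $h_k$ of $Y$, each nontrivial element is killed by only finitely many $\rho_k\circ(h_k)_*$. Then $\rho_k$ is a Kleinian surface group for all large $k$.

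\bigskip\noindent{\bf Earlier work.}
The Simple Loop Conjecture was proved by Gabai \cite{gabai} when the target is a surface, by Hass \cite{hass} for Seifert manifolds, by Rubinstein and Wang \cite{RW} for graph manifolds, and by Zemke \cite{zemke} for Sol manifolds. To our knowledge it remains open for hyperbolic targets, and no bound in terms of the genus was known there. Cooper and Manning \cite{CM} and Louder \cite{louder} showed that it fails for general representations into $\PSL$. Louder constructs non-faithful $n$-incompressible representations for every $n$, so discreteness is essential in Theorem \ref{hyperbolic}.

Several ideas in the proof have precedents. Wrapping was discovered by Anderson and Canary \cite{AC} and described for surface groups by McMullen \cite{mcmullen}; we use the wrapped surfaces of \cite[\S3]{BBCL}. Bromberg \cite{bromberg} showed, for punctured tori, that a rank two extension is discrete when its wrapped surface subgroups are. Section \ref{filling} extends this idea and iterates it. Biringer and Souto \cite{BS} applied the covering theorem to limits of non-faithful representations. Convexity arguments showing that subgroups survive Dehn filling appear in Cooper--Long \cite{CL} and Baker--Cooper \cite{BC}.

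\bigskip\noindent{\bf Outline of the paper:}
Section \ref{background} collects background, and section \ref{combination} gives the combination lemmas.

In section \ref{thick} we prove Theorem \ref{hyperbolic} for manifolds with a lower bound on the lengths of closed geodesics. Cusps are allowed. A sequence of counterexamples would converge on the complement of a multicurve of parabolics. We measure the gap which opens between the two sides of each of these curves, and argue by induction according to the signs of the gaps.

In section \ref{filling} we show that the conclusion passes from a manifold to any long Dehn filling of one cusp, \emph{with the same constant $n$}. Wrapping the surface around the cusp in the direction of the filling slope does not change its image in the filled manifold, so all the wrapped surfaces are injective before filling. We stack them into one larger group and show that its filling embeds.

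In section \ref{conclusion} we drill short geodesics one at a time until none remain, and then pass from hyperbolic manifolds to all 3-manifolds.

\section{Background}\label{background}

This section fixes notation and states the known results we need.

A \emph{curve} on $Y$ is an essential, non-peripheral simple closed curve. It is \emph{parabolic} for a representation $\rho$ if its image is parabolic. If $Q$ is a multicurve of parabolic curves, the components of $Y-Q$ are called \emph{pieces}. The restriction of a relative, $n$-incompressible representation to a piece is again relative and $n$-incompressible.

\subsection{Kleinian surface groups and their cusps}

We call $\rho$ \emph{Kleinian} if it is relative, discrete and faithful. By Bonahon \cite{bonahon}, $N_\rho=\Ht/\rho(\pi_1(Y))$ is then homeomorphic to $\operatorname{int}(Y)\times\mathbb R$, preserving orientation. A parabolic curve is \emph{upward} or \emph{downward} according to the side of a level surface on which its cusp lies. The upward curves form a multicurve, as do the downward curves. Every parabolic element is conjugate to a power of one of these curves or of a boundary component.

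The \emph{top ends} correspond to the components of the complement of the upward curves, and the \emph{bottom ends} to those of the downward curves. Each end is geometrically finite or degenerate. The domain of discontinuity is the disjoint union $\Omega^+(\rho)\cup\Omega^-(\rho)$ of the parts facing top and bottom ends. If $\rho$ is geometrically finite, both parts are nonempty, and the limit set is the frontier of each.

We use four standard facts. The first three also hold with top and bottom interchanged.

\medskip\noindent(K1) A parabolic curve in a piece $W$ is upward for $\rho|_W$ if and only if it is upward for $\rho$. Indeed, an annulus joining the curve to its cusp lifts to the cover associated to $W$.

\medskip\noindent(K2) Let $P$ be a multicurve of upward curves. The top ends of the cover associated to a piece of $Y-P$ map homeomorphically to the top ends of $N_\rho$ over that piece. So, as $H$ ranges over the stabilizers of the lifts of these pieces to the universal cover of $Y$, the sets $\Omega^+(\rho|_H)$ are pairwise disjoint unions of components of $\Omega^+(\rho)$.

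\medskip\noindent(K3) For a boundary component $\beta$, a \emph{$\beta$-coordinate} is a coordinate $z$ on the sphere in which $\rho(\beta)$ is $z\mapsto z+1$. We orient $\partial Y$ by the convention, independent of $\rho$, for which moving up along the cusp increases $\im z$. When using such a coordinate we omit $\infty$ from limit sets. If the limit set lies in $\{\im z\le a\}$, then $\{\im z>a\}\subset\Omega^+(\rho)$. If $\rho$ is geometrically finite, the limit set lies in a horizontal strip.

\medskip\noindent(K4) There is $R=R(Y)$ such that every point in the convex hull of the limit set is moved at most $2R$ by a nontrivial element of $\rho(\pi_1(Y))$. See \cite{canary}.

\subsection{The covering theorem}

\begin{theorem}[Thurston \cite{thurston}, Canary \cite{canary}]\label{covering}
Let $\rho$ be Kleinian, let $N_\rho\to\hat N$ be a locally isometric covering, and let $E$ be a degenerate end of $N_\rho$. Then either $\hat N$ has finite volume and $\rho$ is a virtual fiber group, or a neighborhood of $E$ finitely covers a product neighborhood of a degenerate end of $\hat N$.
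\end{theorem}

As usual, ends are taken in the complement of the cusps. A virtual fiber group has no parabolic curves. So if a Kleinian representation into a lattice has a parabolic curve, then it and its restrictions to pieces are geometrically finite.

\subsection{Lipschitz surfaces}

An essential simple proper arc in $Y$ determines two boundary loops which do not commute. Their commutator is one of two standard words in a pair of pants. Fix $n_0$ so that these words have at most $n_0$ self-intersections.

\begin{lemma}\label{lipschitz}
A relative, $n_0$-incompressible representation of $\pi_1(Y)$ into a lattice $\Gamma$ is induced by a 1-Lipschitz map to $\Ht/\Gamma$ from a finite area hyperbolic structure on $\operatorname{int}(Y)$.
\end{lemma}

\begin{proof}
For closed $Y$ this is the domination theorem of Deroin and Tholozan \cite{DT}. Otherwise choose an ideal triangulation. The two parabolics at the ends of an edge do not commute, so they have distinct fixed points. Straightening the triangles gives a pleated surface.
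\end{proof}

\subsection{Drilling and filling}

In a finite volume hyperbolic 3-manifold, the \emph{standard neighborhood} of a cusp is the horoball neighborhood whose boundary torus has systole $1$. These neighborhoods are embedded and disjoint, and each has volume at least $\sqrt3/4$. The \emph{normalized length} of a slope is its length on a horospherical torus scaled to have area one.

\begin{theorem}[Hodgson--Kerckhoff \cite{HK}; see also \cite{FPS}]\label{drill}
For each $L$ there is $\epsilon>0$ with the following property. If $c$ is a primitive closed geodesic of length less than $\epsilon$ in a finite volume hyperbolic 3-manifold $N$, then $N'=N-c$ is hyperbolic, the meridian of $c$ has normalized length at least $L$, and $\vol(N')\le\vol(N)+1/5$.
\end{theorem}

We also use the Gromov--Thurston $2\pi$ theorem \cite{BH}. If a slope $s$ has length greater than $2\pi$ on the boundary of an embedded horoball neighborhood $H\subset N'$, then the filling $N'(s)$ has a complete negatively curved metric which agrees with that of $N'$ outside $H$.

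\section{Combination along subsurfaces}\label{combination}

In this section we give the forms of Maskit's combination argument \cite{maskit} that will be needed. For an oriented edge $e$ of a tree, $\bar e$ denotes the reversed edge.

\begin{lemma}\label{pingpong}
Let $G$ act without inversions on a tree with no vertex of valence two, and let $\Phi:G\to\PSL$ be injective on vertex groups. Suppose that nonempty open sets $U(e)$ in the sphere are assigned equivariantly to the oriented edges, so that
\begin{enumerate}
\item[(i)] $U(e)$ is the interior of the complement of $U(\bar e)$, and
\item[(ii)] distinct edges with the same initial vertex have disjoint sets.
\end{enumerate}
Then $\Phi$ is injective.
\end{lemma}

\begin{proof}
If $e'$ follows $e$ in a reduced path, then $U(e')$ misses $U(\bar e)$, so $U(e')\subset U(e)$. The inclusion is strict, since there is a third edge at their common vertex. A nontrivial element $g$ of the kernel fixes no vertex, so it translates an axis. For a suitably oriented edge $e$ of this axis, $U(e)=\Phi(g)U(e)=U(ge)\subsetneq U(e)$, which is absurd.
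\end{proof}

Write $G_v$ and $G_e$ for vertex and edge groups, and $\hull(H)$ for the convex hull of the limit set of $\Phi(H)$.

\begin{lemma}\label{hulls}
In the situation of Lemma \ref{pingpong}, suppose that $\Phi(G)$ lies in a lattice. Suppose that each $\Phi(G_e)$ is non-elementary and geometrically finite, with domain of discontinuity $U(e)\cup U(\bar e)$. Suppose also that $U(e)$ lies in the domain of discontinuity of $\Phi(G_v)$, where $v$ is the initial vertex of $e$. Then:
\begin{enumerate}
\item The union of the sets $\hull(G_v)$ is convex.
\item If $\Phi(g)$ is parabolic and $g$ fixes no vertex, then $\Phi(g)$ shares its fixed point with a parabolic element of some $\Phi(G_e)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $V(e)$ be the union of the open half-spaces over round discs in $U(e)$. The complement of $\hull(G_e)$ is the disjoint union of the open sets $V(e)$ and $V(\bar e)$.

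Take $y\in\hull(G_v)$ and $y'\in\hull(G_{v'})$, and let $e_1,\dots,e_m$ be the reduced path from $v$ to $v'$. Since $U(e_i)\subset U(e_1)$ misses the limit set of $\Phi(G_v)$, we have $y\notin V(e_i)$. Likewise $y'\notin V(\bar e_i)$. So the segment $[y,y']$ meets $\hull(G_{e_i})$, say at $y_i$. Consecutive points of the sequence $y,y_1,\dots,y_m,y'$ lie in the hull of a common vertex group, and the segments between them cover $[y,y']$. This proves (1).

For (2), choose $e$ on the axis of $g$ with $\Phi(g)U(e)\subset U(e)$ and $\Phi(g)^{-1}U(\bar e)\subset U(\bar e)$. The fixed point of $\Phi(g)$ lies in the closure of both sets, hence in the limit set of $\Phi(G_e)$. It is a cusp point of a lattice, so it is not conical. By geometric finiteness it is a parabolic fixed point of $\Phi(G_e)$.
\end{proof}

Next we combine along curves. Let $\rho$ be a relative representation into a lattice, let $Q$ be a multicurve of parabolic curves, and suppose that $\rho$ is injective on each piece. For $\gamma\in Q$, choose a lift of $\gamma$ to the universal cover, and call the two adjacent lifted pieces \emph{left} and \emph{right}. Let $z$ be a $\gamma$-coordinate for the left piece. Then $-z$ is one for the right piece. Let $\Lambda_l$ and $\Lambda_r$ be the limit sets of their stabilizers.

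\begin{lemma}\label{wide}
\begin{enumerate}
\item Suppose that $\rho$ is injective and a horizontal line separates $\Lambda_l$ from $\Lambda_r$. Then $\gamma$ is downward if $\Lambda_l$ is below the line, and upward if it is above.
\item If $\inf\im\Lambda_r\ge\sup\im\Lambda_l+2$ for every $\gamma\in Q$, then $\rho$ is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By (K1) we may restrict to the component of $Y-(Q-\gamma)$ containing $\gamma$. Suppose that $\Lambda_l$ is below the line and $\gamma$ is upward. By (K3) and (K2), the half-plane above the line lies in $\Omega^+(\rho)$. This is impossible, since it contains $\Lambda_r$. The other case is symmetric.

(2) Use the tree dual to $Q$. For the edge from left to right, let $U(e)$ and $U(\bar e)$ be the half-planes above and below the line midway between $\sup\im\Lambda_l$ and $\inf\im\Lambda_r$. The set $U(e)$ lies in a component of the domain of discontinuity of the left group, at height at least $1$ above its limit set. This component is simply connected. By the Schwarz lemma, $\rho(\gamma)$ moves each point of $U(e)$ less than $1$ in its Poincar\'e metric. The same holds for $U(\bar e)$ and the right group. Distinct edges at a vertex have non-commuting stabilizers, so the Collar Lemma gives (ii). Now apply Lemma \ref{pingpong}.
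\end{proof}

\section{Convergence in the absence of short geodesics}\label{thick}

In this section we prove the following case of Theorem \ref{hyperbolic}. Fix $\epsilon>0$, smaller than the Margulis constant.

\begin{proposition}\label{thickcase}
There is $n=n(Y,\epsilon)$ such that, if $N$ is a finite volume hyperbolic 3-manifold with no closed geodesic shorter than $\epsilon$, then every relative, $n$-incompressible representation $\pi_1(Y)\to\pi_1(N)$ is faithful.
\end{proposition}

A \emph{thick sequence} on $Y$ is a sequence of relative representations $\rho_k:\pi_1(Y)\to\pi_1(N_k)$, where each $N_k$ is such a manifold, $\rho_k$ is $n_k$-incompressible, and $n_k\to\infty$. We must show that $\rho_k$ is injective for large $k$. We pass to subsequences without comment. To \emph{remark} the sequence is to precompose the $\rho_k$ with orientation-preserving homeomorphisms of $Y$. Remarking and restriction to pieces both give thick sequences.

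\subsection{Convergent sequences}

For each boundary component $\beta$, fix $u\in\pi_1(Y)$ which does not commute with $\beta$. The \emph{reference point} $z_\beta(\rho)$ is the limit point $\rho(u)(\infty)$, read in a $\beta$-coordinate.

\begin{lemma}\label{convergent}
If a thick sequence $\{\rho_k\}$ converges to $\rho$, then $\rho$ is Kleinian and $N_\rho$ has no closed geodesic shorter than $\epsilon$. Moreover, there is $C$ such that for large $k$:
\begin{enumerate}
\item $\rho_k$ is injective;
\item every upward (downward) curve of $\rho$ is an upward (downward) curve of $\rho_k$;
\item if the top end of $N_\rho$ abutting $\beta\subset\partial Y$ is geometrically finite, then the limit set of $\rho_k$ lies in $\{\im z\le\im z_\beta(\rho_k)+C\}$. The symmetric statement holds for bottom ends.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $\rho$ is not discrete and faithful. Then there is $w\ne1$ such that $\rho(w)$, and its conjugates by a fixed set of generators, all move a given point less than the Margulis constant. Choose a generator $u$ which does not commute with $w$. By the Margulis Lemma, $\rho_k$ kills the nontrivial element $[w,uwu^{-1}]$ for all large $k$. This contradicts $n_k\to\infty$. So $\rho$ is Kleinian. Translation length is continuous, so $N_\rho$ has no closed geodesic shorter than $\epsilon$, and each parabolic of $\rho$ is parabolic for $\rho_k$ when $k$ is large.

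We may assume that the lattices $\pi_1(N_k)$ converge geometrically. Let $\hat N$ be the limit manifold and $\pi:N_\rho\to\hat N$ the covering map. If $\hat N$ has finite volume, then for large $k$ the manifold $N_k$ is $\hat N$ or a Dehn filling of it with short cores \cite{thurston}. The second is excluded. So $\rho_k$ is conjugate to $\rho$, and the conclusions hold. Assume now that $\hat N$ has infinite volume.

We cut off each end of $N_\rho$ along a properly embedded surface. In a geometrically finite end we use a smooth strictly convex surface which, in the cusps, is equidistant from a totally geodesic annulus. In a degenerate end we use Theorem \ref{covering} to choose a level surface $W$, vertical in the cusps, which finitely covers an embedded two-sided surface $F\subset\hat N$. What remains is a submanifold $M\subset N_\rho$ which is a deformation retract and is compact outside the cusps.

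There are embeddings $\psi_k$ of larger and larger compact subsets of $\hat N$ into $N_k$ which converge smoothly to isometries \cite{CEG}. Since the $N_k$ have no short geodesics, the cusps of $\hat N$ correspond to cusps of $N_k$. We may take $\psi_k$ to be affine on their horospheres and to preserve vertical rays. Then $\psi_k\circ\pi$ extends to an immersion $M\to N_k$ which induces $\rho_k$, and the pulled-back metric is complete. We enlarge $M$ to a complete hyperbolic manifold without boundary.

For large $k$, the convex components of $\partial M$ are still convex in the new metric. To each we attach a product, using the outward normal exponential map.

Now let $W\subset\partial M$ lie in a degenerate end. It finitely covers the properly embedded surface $F_k=\psi_k(F)$. If $F_k$ were not $\pi_1$-injective, the Loop Theorem would give an essential simple loop on $F_k$ which is trivial in $N_k$. A component of its preimage in $W$ would be an essential simple loop killed by $\rho_k$. So $F_k$ is $\pi_1$-injective, and $W$ lifts to an embedding in the cover of $N_k$ associated to $\rho_k(\pi_1(W))$. By van Kampen's theorem, each side of $W$ in this cover has fundamental group $\pi_1(W)$. We attach to $M$ the side which faces away from $M$.

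The result is a complete hyperbolic manifold $K$ with $\pi_1(K)=\pi_1(M)$, together with a local isometry $K\to N_k$. This map is a covering, so $\rho_k$ is injective and $K=N_{\rho_k}$. Each cusp of $M$ lies on the same side of a level surface in $K$ as in $N_\rho$, which gives (2).

For (3), consider the part of the convex surface which lies in the cusp of $\beta$. The normal rays from it sweep out a region which embeds in $K$. This region contains the quotient by $\rho_k(\beta)$ of the half-space over $\{\im z>\im z_\beta(\rho_k)+C\}$, with $C$ independent of $k$. So this half-plane contains no limit points.
\end{proof}

\subsection{Frames and gaps}

A \emph{frame} for a thick sequence is a multicurve $Q$, possibly empty, whose curves are parabolic for every $\rho_k$, such that the restrictions of $\rho_k$ to each piece $W$ converge up to conjugation. We write $\rho^W$ for the limit. By Lemma \ref{convergent}, $\rho_k$ is injective on each piece for large $k$.

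For $\gamma\in Q$, let $z_l\in\Lambda_l$ and $z_r\in\Lambda_r$ be the reference points of the left and right pieces, both read in the coordinate of the left piece. Set
$$\gap_k(\gamma)=\im z_r-\im z_l.$$
This is unchanged if left and right are interchanged, or if we remark by a Dehn twist about $\gamma$. Other choices of reference elements change it by a bounded amount. Reversing the orientation of $Y$ changes its sign and interchanges upward and downward. A frame is \emph{reduced} if each of its gaps tends to $+\infty$ or to $-\infty$.

\begin{lemma}\label{frames}
If $\gamma$ belongs to a frame $Q$ and $\gap_k(\gamma)$ is bounded, then $Q-\gamma$ is a frame after remarking by Dehn twists about $\gamma$. Every thick sequence has a reduced frame after remarking.
\end{lemma}

\begin{proof}
A Dehn twist about $\gamma$ changes $z_r-z_l$ by $\pm1$, so we may arrange that $z_l=0$ and that $z_r$ converges. Then the left and right groups converge together. If they come from the same piece, so does the element conjugating one to the other, since it is determined by its effect on a boundary parabolic and a reference point. These elements generate the group of the new piece. This proves the first claim.

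For the second, remark so that a fixed multicurve $Q$ is a maximal multicurve of parabolic curves for each $\rho_k$. Apply Lemma \ref{lipschitz} to each piece. The resulting hyperbolic surface has no simple closed geodesic shorter than $\epsilon$, since the image of such a curve would be parabolic or trivial. By Mumford's compactness theorem, we may remark the piece so that a fixed generating set moves some point of $\Ht$ a bounded distance. So $Q$ is a frame. Now delete curves with bounded gap, one at a time.
\end{proof}

Proposition \ref{thickcase} follows from Lemma \ref{frames} and the next lemma. Its second conclusion is needed for the induction.

\begin{lemma}\label{induction}
Let $Q$ be a reduced frame for a thick sequence on $Y$. For large $k$, the representation $\rho_k$ is injective. A curve $\gamma\in Q$ is downward for $\rho_k$ if $\gap_k(\gamma)\to+\infty$, and upward if $\gap_k(\gamma)\to-\infty$.
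\end{lemma}

\begin{proof}
We induct first on the number of curves in a pants decomposition of $Y$, and then on the number of curves in $Q$. If $Q$ is empty, apply Lemma \ref{convergent}.

Suppose that $Q$ has at least two curves. The component of $Y-(Q-\gamma)$ containing $\gamma$ is then a proper subsurface, and by induction $\gamma$ has the asserted side there. So by (K1) it will be enough to prove injectivity. The side of $\gamma$ needs a separate argument only when $Q=\{\gamma\}$.

\medskip\noindent\emph{Case 1. Some $\gamma\in Q$ has gap tending to $+\infty$, and there is a curve $\delta$ which either lies in $Q$ and has gap tending to $-\infty$, or is an upward curve of some $\rho^W$.}

The curves $\gamma$ and $\delta$ are disjoint. On each component of $Y-\delta$, and on each component of $Y-\gamma$, the curves of $Q$ which it contains form a reduced frame. By induction, $\rho_k$ is injective on all these components. Also $\gamma$ is downward in the component $Y_1$ of $Y-\delta$ which contains it. Similarly $\delta$ is upward in the component $Y_2$ of $Y-\gamma$ which contains it. This follows by induction if $\delta\in Q$, and from Lemma \ref{convergent}(2) and (K1) otherwise.

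The cover of $Y$ by $Y-\delta$ and $Y-\gamma$ presents $\pi_1(Y)$ as a bipartite graph of groups, whose edges are the pieces of $Y-(\gamma\cup\delta)$. Each of these pieces lies in $Y_1$ or $Y_2$, so the edge groups are geometrically finite. In the associated tree, let $U(e)$ be $\Omega^-$ of the edge group if $e$ starts at a component of $Y-\delta$, and $\Omega^+$ of the edge group otherwise. Vertices over $Y_1$ and $Y_2$ have infinite valence and satisfy (ii) by (K2). All other vertices have valence one. By Lemma \ref{pingpong}, $\rho_k$ is injective, and by (K1), $\gamma$ is downward.

\medskip
The same argument applies with the orientation of $Y$ reversed. So we may now assume that every gap tends to $+\infty$ and that no $\rho^W$ has an upward curve. Each $\rho^W$ then has a single top end.

\medskip\noindent\emph{Case 2. The top end of every $\rho^W$ is geometrically finite.}

By Lemma \ref{convergent}(3), $\inf\im\Lambda_r-\sup\im\Lambda_l\to+\infty$ for every $\gamma\in Q$. Lemma \ref{wide} shows that $\rho_k$ is injective and that every curve of $Q$ is downward.

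\medskip\noindent\emph{Case 3. The top end of some $\rho^W$ is degenerate.}

We first describe a way to decrease the gaps in this situation. There are pleated surfaces homotopic to $W$ which exit the top end \cite{bonahon}. Far out in the end they have no simple closed geodesic shorter than $\epsilon$, since they miss the downward cusps. By Mumford's theorem there are a constant $A_0$, depending only on $\epsilon$ and $Y$, and homeomorphisms $h_j$ of $W$ fixing $\partial W$, such that a fixed generating set moves a point $x_j$ at most $A_0$ under $\rho^W\circ(h_j)_*$. The points $x_j$ exit the top end. They stay a bounded distance from a fixed horosphere of each boundary cusp, and on that horosphere they stay a bounded distance from the point over the reference point. Hence, in a fixed $\beta$-coordinate,
$$\im z_\beta(\rho^W\circ(h_j)_*)\to+\infty\qquad\text{for each }\beta\subset\partial W.$$
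So if $j$ is large and fixed, remarking by $h_j$ decreases the sum of the gaps by more than $1$, and changes each gap by an amount bounded independently of $k$.

Fix $A>A_0$, large enough that on each piece the generators move some point at most $A$ under every $\rho_k$. For each $k$, consider all remarkings which preserve each curve of $Q$ and its two sides, which keep this bound $A$ on each piece, and for which every gap is nonnegative. The identity is one of them. Choose one whose sum of gaps is within $1$ of the infimum, and call the result $\rho_k'$. Then $Q$ is a frame for $\{\rho_k'\}$, and each gap either is bounded or tends to $+\infty$.

Suppose that all the new gaps tend to $+\infty$. By the choice of $\rho_k'$ and the remarking just described, Case 3 cannot hold for the new sequence. So Case 1 or Case 2 holds for it, and we are done.

Otherwise Lemma \ref{frames} gives a reduced frame with fewer curves, so $\rho_k$ is injective by induction. It remains to show that $\gamma$ is downward when $Q=\{\gamma\}$. In that case we may assume that $\rho_k'$ converges on all of $Y$, to $\rho'$ say. By Lemma \ref{convergent}(2) it is enough to show that $\gamma$ is downward for $\rho'$. Suppose that it is upward.

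Let $W$ be the piece on either side of $\gamma$, and consider the bottom end of $\rho'|_W$ which abuts that side. If this end were degenerate, it would finitely cover an end of $N_{\rho'}$, by Theorem \ref{covering}. A subsurface group is its own commensurator, so the covering would have degree one. Then $N_{\rho'}$ would have a bottom end abutting $\gamma$, and $\gamma$ would be downward. So the end is geometrically finite, on both sides of $\gamma$. By Lemma \ref{convergent}(3), there is $C$ such that
$$\inf\im\Lambda_l\ge\im z_l'-C\quad\text{and}\quad\sup\im\Lambda_r\le\im z_r'+C,$$
where $z_l'$ and $z_r'$ are the new reference points. The remarking changes $\Lambda_l$ and $\Lambda_r$ only by horizontal translations, and the old reference points lie in these sets. So the old gap is at most the new gap plus $2C$. This contradicts $\gap_k(\gamma)\to+\infty$.
\end{proof}

\section{Wrapping and Dehn filling}\label{filling}

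In this section we remove the hypothesis on short geodesics, one geodesic at a time. Say that a finite volume hyperbolic 3-manifold $N$ has property $(I_n)$ if every relative, $n$-incompressible representation $\pi_1(Y)\to\pi_1(N)$ is faithful.

\begin{proposition}\label{step}
There are $\epsilon>0$ and $n_1$, depending only on $Y$, with the following property. Let $c$ be a primitive closed geodesic of length less than $\epsilon$ in $N$, and let $n\ge n_1$. If $N'=N-c$ has property $(I_n)$, then so does $N$.
\end{proposition}

Let $q:\pi_1(N')\to\pi_1(N)$ be the filling homomorphism. Let $T$ be the new cusp of $N'$, and let $s$ be the slope on $T$ given by the meridian of $c$.

\subsection{Lifting to the drilled manifold}

\begin{lemma}\label{lift}
For suitable $\epsilon$ and $n_1$, every relative, $n_1$-incompressible $\rho:\pi_1(Y)\to\pi_1(N)$ has the form $q\circ\phi$ with $\phi$ relative.
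\end{lemma}

\begin{proof}
Take $n_1\ge n_0$, and let $f:X\to N$ be given by Lemma \ref{lipschitz}. Fix $\mu>0$ smaller than the Margulis constants in dimensions two and three. The thin part of $X$, consisting of points on essential loops shorter than $\mu$, is a union of collars and cusps. Their boundary curves have length at most $2\mu$.

The components of the thick part have bounded geometry. So there are constants $L_0$ and $n_1$ such that each thick point is the base point of two loops of length at most $L_0$ whose commutator is essential and has at most $n_1$ self-intersections.

Let $B$ be the $\mu$-Margulis tube about $c$, and let $B_0$ be the smaller tube of points at distance at least $L_0$ from $N-B$. No thick point maps into $B_0$, since the two loops would then commute in $\pi_1(N)$. Let $A$ be a thin component whose image meets $B_0$. Its core is not killed, so $f(A)$ lies in the thin part of $N$, hence in $B$. In particular $A$ is a collar.

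Project the two curves $f(\partial A)$ to the flat torus $\partial B_0$. The projections have length at most $2\mu$. They are homotopic in $B$, so their classes differ by a multiple of the meridian. The radius of $B_0$ tends to infinity as $\epsilon\to0$, so for small $\epsilon$ the meridian is longer than $4\mu$, and the classes are equal. Since $\pi_1(B-c)\to\pi_1(B)$ is onto and $B$ is aspherical, $f|_A$ is homotopic rel boundary to a map into $B-c$. Doing this for each such $A$ moves $f$ into $N'$ without changing it in the cusps.
\end{proof}

For the rest of the section, assume that $N'$ has property $(I_n)$, and fix a relative, $n$-incompressible $\rho:\pi_1(Y)\to\pi_1(N)$. A \emph{lift} is a relative representation $\phi$ into $\pi_1(N')$ with $q\circ\phi$ conjugate to $\rho$. Every lift is $n$-incompressible, so \emph{every lift is Kleinian}.

A \emph{$T$-curve} of a lift is a curve whose image is conjugate into $\pi_1(T)$. Its image is linearly independent of $s$, because $\rho$ kills no curve and $\pi_1(N)$ is torsion-free. No boundary component maps into a conjugate of $\pi_1(T)$, since $\rho$ is relative.

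\subsection{Wrapped surfaces}

Let $P$ be a nonempty multicurve of $T$-curves of a lift $\phi$. Set
$$X_P=(Y\times[0,1])-(P\times\{1/2\}).$$
The group $\pi_1(X_P)$ is obtained from $\pi_1(Y\times\{0\})$ by adjoining, for each $\delta\in P$, a meridian $m_\delta$ which commutes with $\delta$. For $j\in\Z^P$, let $f_j:Y\to X_P$ be obtained from $Y\times\{0\}$ by wrapping a collar of each $\delta$ a total of $j_\delta$ times around the corresponding torus, as in \cite[\S3.1]{BBCL}. Write $0$ and $1$ for the constant vectors. Then $f_0$ is the bottom surface, and $f_1$ is homotopic to the top surface.

We use two homomorphisms $r_0,r_1:\pi_1(X_P)\to\pi_1(Y)$. Both are the identity on the bottom surface, and $r_0(m_\delta)=1$, while $r_1(m_\delta)=\delta$. Then $r_0\circ f_j$ is the identity. With suitable orientations, $r_1\circ f_j$ is the multitwist $D^j$ with exponent $j_\delta$ about $\delta$.

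Extend $\phi$ to $\pi_1(X_P)$ by sending $m_\delta$ to the element of slope $s$ in the cusp subgroup containing $\phi(\delta)$. Of the two such elements, choose the one for which increasing $j_\delta$ raises $\Lambda_r$ relative to $\Lambda_l$. Let $\phi[j]$ be the composition of this extension with $f_j$. Each $\phi[j]$ is a lift. It agrees with $\phi$ on the pieces of $Y-P$, up to conjugation, and $(\phi[j])[j']=\phi[j+j']$.

By (K1), the side of $\delta$ for $\phi[j]$ depends only on $j_\delta$. The limit sets of the pieces lie in horizontal strips, and $s$ is not horizontal. So by Lemma \ref{wide}(1), $\delta$ is downward when $j_\delta\gg0$ and upward when $j_\delta\ll0$. Hence there is $j$ such that all curves of $P$ are upward for $\phi[j]$ and downward for $\phi[j+1]$. We call such a pair a \emph{flip} along $P$.

The next lemma says that a surface cannot be wrapped around a cusp which is crossed by another parabolic.

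\begin{lemma}\label{unwrapped}
Suppose that every curve of $P$ is upward for $\phi$ and crosses some parabolic curve of $\phi$. Then $(\phi,\phi[1])$ is a flip.
\end{lemma}

\begin{proof}
Choose a flip $(\phi[j],\phi[j+1])$, and let $\Phi$ be the extension of $\phi[j]$ to $\pi_1(X_P)$. Cutting along $(Y-P)\times\{1/2\}$ presents $\pi_1(X_P)$ as a graph of groups. It has two vertices, the bottom and top surfaces, and one edge for each piece. Let $U(e)$ be $\Omega^+$ of the edge group for edges directed upward, and $\Omega^-$ for edges directed downward. By (K2), Lemmas \ref{pingpong} and \ref{hulls} apply. In particular $\Phi$ is injective.

Let $\delta\in P$, and let $\gamma$ be a parabolic curve of $\phi$ which crosses $\delta$. Put $g=f_{-j}(\gamma)$, so that $\Phi(g)=\phi(\gamma)$ is parabolic.

Suppose that $g$ fixes no vertex. By Lemma \ref{hulls}(2) and the injectivity of $\Phi$, it commutes with a nontrivial element of an edge group. Applying $r_0$, we find that $\gamma$ commutes with a nontrivial element carried by $Y-P$. This is impossible, since $\gamma$ crosses $\delta$.

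So $g$ is conjugate to $f_i(w)$ for some $w$ and some $i\in\{0,1\}$. Applying $r_0$ shows that $w$ is conjugate to $\gamma$. Applying $r_1$ then gives $D^{-j}(\gamma)=D^i(\gamma)$. A multitwist which fixes $\gamma$ has exponent zero on every curve crossing $\gamma$, so $-j_\delta=i$. If $i=1$, then $\delta$ has the same side for $\phi$ as for $\phi[j+1]$, which is false. So $j_\delta=0$.
\end{proof}

The symmetric statement holds for downward curves, with the flip $(\phi[-1],\phi)$.

\subsection{Stacking the wrapped surfaces}

\begin{lemma}\label{stack}
There are a subgroup $G<\pi_1(N')$, a homomorphism $r:G\to\pi_1(Y)$, and a nonempty $G$-invariant convex set $\mathcal C\subset\Ht$ such that:
\begin{enumerate}
\item $G$ contains the image of a lift $\phi_0$, and $r\circ\phi_0$ is the identity.
\item Every point of $\mathcal C$ is moved at most $2R$ by a nontrivial element of $G$, where $R$ is the constant of (K4).
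\item If $G$ meets a conjugate $Z$ of $\pi_1(T)$ nontrivially, then $G\cap Z$ has rank two and contains the elements of slope $s$, and $r$ kills these elements. Moreover $\mathcal C$ contains a ray tending to the fixed point of $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with any lift $\phi$. If it has no $T$-curves, let $\phi_0=\phi$, let $G$ be its image, and let $\mathcal C$ be the convex hull of its limit set.

Otherwise let $P_0$ be a maximal multicurve of $T$-curves of $\phi$, and let $(\phi_0,\phi_1)$ be a flip along $P_0$. By maximality, every other $T$-curve of $\phi_0$ or $\phi_1$ crosses $P_0$. So the downward $T$-curves of $\phi_1$ are exactly the curves of $P_0$, and each upward $T$-curve of $\phi_1$ crosses $P_0$.

Suppose inductively that $(\phi_{i-1},\phi_i)$ is a flip along $P_{i-1}$, where $i\ge1$, and that each upward $T$-curve of $\phi_i$ crosses $P_{i-1}$. Let $P_i$ be the set of these upward curves. If $P_i$ is empty, stop. Otherwise Lemma \ref{unwrapped} shows that $\phi_i$ and $\phi_{i+1}=\phi_i[1]$ form a flip along $P_i$. An upward $T$-curve of $\phi_{i+1}$ which does not cross $P_i$ would lie in a piece of $Y-P_i$. By (K1) it would be an upward $T$-curve of $\phi_i$ not in $P_i$, which is impossible. So the induction continues.

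Proceed symmetrically downward from $\phi_0$, taking $P_{i-1}$ to be the set of downward $T$-curves of $\phi_i$ for $i\le0$. We obtain lifts $\phi_i$ indexed by a finite or infinite interval of integers. Let
$$X=(Y\times\mathbb R)-\bigcup_i\big(P_i\times\{i+1/2\}\big).$$
The extensions to the manifolds $X_{P_i}$ fit together to give $\Phi:\pi_1(X)\to\pi_1(N')$. This restricts to $\phi_i$ on $Y\times\{i\}$ and takes meridians to elements of slope $s$.

Present $\pi_1(X)$ as a graph of groups with one vertex for each $Y\times\{i\}$ and one edge for each piece of each $Y-P_i$. As before, let $U(e)$ be $\Omega^+$ or $\Omega^-$ of the edge group according as $e$ is directed upward or downward. For $\phi_i$, the curves of $P_i$ are upward and those of $P_{i-1}$ are downward. So (K2) gives the hypotheses of Lemmas \ref{pingpong} and \ref{hulls}, and $\Phi$ is injective.

Let $G$ be the image of $\Phi$, let $r$ be induced by the projection $X\to Y$, and let $\mathcal C$ be the union of the hulls of the vertex groups. This set is convex by Lemma \ref{hulls}(1). Property (1) is clear, and (2) follows from (K4).

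For (3), Lemma \ref{hulls}(2) shows that $Z$ meets some vertex group nontrivially. So $\mathcal C$ contains a ray as required, and $Z$ contains a $G$-conjugate of $\phi_i(\delta)$ for some $T$-curve $\delta$ of some $\phi_i$. We claim that $\delta\times\{i\}$ is homotopic in $X$ to a longitude of a removed curve. By symmetry assume $i\ge1$. If $\delta$ is upward, it lies in $P_i$. If it is downward, then either it lies in $P_{i-1}$, or it lies in a piece of $Y-P_{i-1}$ and is a downward $T$-curve of $\phi_{i-1}$. In the last case we descend one level and repeat. The descent ends, because the downward $T$-curves of $\phi_1$ lie in $P_0$. This proves the claim. The meridian of the removed curve gives the required elements of slope $s$, and $r$ kills it.
\end{proof}

\subsection{Filling the stack}

\begin{proof}[Proof of Proposition \ref{step}]
There is a universal constant $c_0$ with the following property. If horoballs in $\Ht$ all meet a convex set, then the convex hull of their union with that set lies within $c_0$ of the union. This follows from thinness of triangles, since a convex hull is a union of tetrahedra.

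Put $D=R+c_0+2$. Let $H_0$ be the standard neighborhood of $T$, and let $H\subset H_0$ be the set of points at depth at least $D$. By Theorem \ref{drill}, we may choose $\epsilon$, depending only on $Y$, so that $s$ has length greater than $2\pi$ on $\partial H$. Give $N$ the negatively curved metric of the $2\pi$ theorem.

Take $G$, $r$ and $\mathcal C$ from Lemma \ref{stack}. Call a lift of $H$ or $H_0$ to $\Ht$ \emph{active} if its stabilizer in $G$ is nontrivial. If a point of $\mathcal C$ lies at depth greater than $R$ in a lift of $H_0$, then an element moving it at most $2R$ preserves that lift, which is therefore active. So each inactive lift of $H$ is at distance at least $D-R$ from $\mathcal C$. It is also at distance at least $2D$ from every other lift of $H$.

Let $\hat{\mathcal C}$ be the closed 1-neighborhood of the convex hull of $\mathcal C$ and the active lifts of $H$. Each active lift meets $\mathcal C$, so $\hat{\mathcal C}$ misses every inactive lift of $H$.

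The quotient $\hat{\mathcal C}/G$ is a complete hyperbolic manifold with convex boundary, and it maps to $N'$ by a local isometry. The preimage of $H$ lies in its interior. By Lemma \ref{stack}(3), each component of this preimage is a finite cover of $H$ to which $s$ lifts. Replace each component by the corresponding cover of the filling solid torus. We obtain a complete negatively curved manifold $K$ with convex boundary, and a local isometry $K\to N$.

By convexity, every nontrivial element of $\pi_1(K)$ is represented by a geodesic loop. Its image is a geodesic loop in $N$, and so is nontrivial. Thus $\pi_1(K)\to\pi_1(N)$ is injective.

The group $\pi_1(K)$ is the quotient of $G$ by its elements of slope $s$, so $r$ descends to it. Hence $\phi_0$ induces an injection $\pi_1(Y)\to\pi_1(K)$. The composition $\pi_1(Y)\to\pi_1(K)\to\pi_1(N)$ is conjugate to $\rho$, so $\rho$ is injective.
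\end{proof}

\section{Conclusion}\label{conclusion}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{hyperbolic}]
Take $\epsilon$ and $n_1$ from Proposition \ref{step}, with $\epsilon$ small enough that Theorem \ref{drill} and Proposition \ref{thickcase} apply. Let $n$ be the larger of $n_1$ and $n(Y,\epsilon)$.

Let $N_0$ be any finite volume hyperbolic 3-manifold. If $N_i$ has a closed geodesic shorter than $\epsilon$, drill a primitive one, and let $N_{i+1}$ be the resulting hyperbolic manifold. Since $N_i$ has at least $i$ cusps,
$$i\sqrt3/4\le\vol(N_i)\le\vol(N_0)+i/5.$$
So the process stops at some $N_m$, which has no closed geodesic shorter than $\epsilon$. By Proposition \ref{thickcase}, $N_m$ has property $(I_n)$. By Proposition \ref{step}, so do $N_{m-1},\dots,N_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $n\ge n_0$ be large enough that Theorem \ref{hyperbolic} applies to $S$ and to each of the finitely many types of essential subsurface of $S$ with negative Euler characteristic. Suppose that $f_*$ is $n$-incompressible. We show that it is injective.

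By Scott's core theorem, the image of $f_*$ is the fundamental group of a compact orientable 3-manifold. It is not cyclic, since some commutator is a simple loop. It is not a nontrivial free product, since the preimage of a point separating the factors would contain an essential simple loop in the kernel. So it is the fundamental group of a compact irreducible manifold with incompressible boundary. After doubling if necessary, we may assume that $M$ is closed and irreducible.

We first treat Seifert pieces. Let $Z$ be a compact orientable Seifert manifold with incompressible boundary, and let $(W,\partial W)\to(Z,\partial Z)$ be an $n$-incompressible map with $\chi(W)<0$. We claim that it is $\pi_1$-injective. If not, double it along the boundary. By Hass's theorem \cite{hass}, which is the Simple Loop Conjecture for Seifert targets, the doubled map kills an essential simple loop. This loop cannot be isotoped into either copy of $W$. By the normal form theorem for graphs of groups, one of its arcs is an essential simple arc in $W$ which is homotopic in $Z$, rel endpoints, into $\partial Z$. The two boundary loops joined by this arc then have commuting images. This contradicts $n\ge n_0$, and proves the claim.

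By geometrization, a possibly empty collection of incompressible tori cuts $M$ into Seifert pieces and finite volume hyperbolic pieces. Make $f$ transverse to these tori, with as few circles in the preimage as possible. All the circles are essential in $S$, so they have nontrivial images. Each complementary component with negative Euler characteristic is $\pi_1$-injective, by the claim or by Theorem \ref{hyperbolic}. The annular components are $\pi_1$-injective as well.

Consider the induced map from the tree dual to the circles to the tree dual to the tori. Suppose that two edges at a vertex have the same image. If the vertex comes from an annulus, that annulus can be pushed across the torus, contrary to minimality. Otherwise two non-commuting peripheral elements of a component have images in the same torus subgroup, contrary to injectivity. So the map of trees is locally injective, hence injective. An element of the kernel of $f_*$ therefore fixes every vertex, and so is trivial.
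\end{proof}

\begin{proof}[Proof of Corollary \ref{virtual}]
Up to homeomorphisms of $S$, there are finitely many essential loops $w_1,\dots,w_m$ with at most $n(g)$ self-intersections. By Scott \cite{scott}, each $w_i$ lifts to a simple loop in some finite cover. Let $\tilde S$ be a characteristic finite cover which factors through all of these. For every homeomorphism $h$, some power of $h(w_i)$ lifts to a simple loop on $\tilde S$. So (1) implies (2), by Theorem \ref{main}.

Any two nontrivial normal subgroups of $\pi_1(S)$ meet nontrivially. So we may choose $w\ne1$ in the normal closure of every $w_i$. If $f$ kills $h(w_i)$, then it kills $h(w)$, so (1) implies (3). The converse implications are immediate.
\end{proof}

\end{document}
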